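# Invariant subalgebras of crossed products are graded modulo the amenable radical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countable group $\Gamma$ with amenable radical $R$ act on a tracial von Neumann algebra $A$, preserving the trace. Zhou proved that, for amenable $A$, every amenable invariant subalgebra $A\subset N\subset A\rtimes\Gamma$ lies in $A\rtimes R$. We remove the amenability assumption on $N$: if $A$ is amenable or $A\subset N$, then $N$ is graded by $\Gamma/R$. The same holds for invariant random subalgebras, and $R$ is optimal for every $\Gamma$. When $R$ is trivial, it follows that every invariant random subalgebra of $L\Gamma$ comes from an invariant random subgroup, and that every algebra between $L\Gamma$ and $L^\infty(X)\rtimes\Gamma$ is a crossed product, for every probability measure preserving action.

## 1. Introduction

Throughout, $\Gamma$ is a countable group and $R=\operatorname{Rad}(\Gamma)$ is its largest amenable normal subgroup. We fix a trace-preserving action of $\Gamma$ on a tracial von Neumann algebra $(A,\tau)$ with separable predual, and put
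$$M=A\rtimes\Gamma,\qquad B=A\rtimes R.$$
The canonical unitaries are denoted $u_g$. A *subalgebra* is a unital von Neumann subalgebra, and $E_N$ is the trace-preserving expectation onto $N$.

A subalgebra is *invariant* if every $u_g$ normalizes it. An *invariant random subalgebra* (IRA) is a conjugation-invariant Borel probability measure on the Effros–Maréchal space of subalgebras of $M$. Invariant subalgebras correspond to the IRAs that are point masses.

Consider three conditions on an IRA:

* **(a)** $A$ is amenable.
* **(b)** Almost every $N$ contains $A$.
* **(c)** Almost every $N$ is amenable.

### Previous results

**Amenable subalgebras.** Amrutam, Hartman and Oppelmayer [AHO] proved that (c) implies $N\subset B$ almost surely when $A=\mathbb C$. Zhou [Z] proved this under (a), (b) and (c) together. In the appendix to [Z], Amrutam and Jiang showed that (c) alone suffices, with the random case indicated in a remark.

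**Arbitrary invariant subalgebras of $L\Gamma$.** A group has the *ISR property* [AJ] if every invariant subalgebra of $L\Gamma$ is $LH$ for a normal subgroup $H$. This is known for several classes, including many higher rank lattices [KP], acylindrically hyperbolic groups with trivial amenable radical [CDS], groups satisfying suitable conditions on their characters [DJ], and mixed identity-free groups [AKP]. Whether it holds for every group with trivial amenable radical is recorded as open in [JX].

Amrutam, Glasner, Hartman and Jiang [AGHJ] proved that IRAs of $L\Gamma$ come from invariant random subgroups for certain arithmetic groups, for finite products of acylindrically hyperbolic groups with trivial amenable radical, and for finite products of mixed identity-free groups.

**Crossed products.** Algebras between $L\Gamma$ and $L^\infty(X)\rtimes\Gamma$ are known to be crossed products for compact ergodic actions of ICC groups [CD, JS], and for weakly compact actions of non-inner amenable groups [CF]. Chifan and Flood [CF] give a counterexample for $\mathbb Z_3\wr\mathbb F_2$, and ask whether triviality of the amenable radical leads to positive results. Amrutam, Dudko, Jiang and Skalski [ADJS] study invariant subalgebras of $M$ under weak mixing and freeness hypotheses. The case left out of their classification is the one where $E_A(N)\not\subset N$.

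### New results

Call a subalgebra $N\subset M$ **graded** if
$$E_N(Bu_g)\subset Bu_g\qquad\text{for every }g\in\Gamma .$$
The space $L^2(M)$ is the orthogonal sum of the closures of the spaces $Bu_g$, indexed by $\Gamma/R$. So a graded $N$ contains all homogeneous components $E_B(xu_g^*)u_g$ of each $x\in N$, and is the weakly closed span of the spaces $N\cap Bu_g$.

**Theorem A.** *If an IRA of $M$ satisfies at least one of* (a), (b), (c), *then almost every $N$ is graded. In case* (c), *almost every $N$ is contained in $B$.*

Case (c) is the known theorem, which we reprove along the way. Cases (a) and (b) are new, already for $A=\mathbb C$ and a single invariant subalgebra. Example 6.1 shows that $R$ cannot be replaced by a smaller subgroup, for any $\Gamma$. It also shows that, for every nonamenable $\Gamma$, the conclusion can fail when none of the three conditions holds.

**Corollary B.** *Suppose that $R=\{e\}$.*

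1. *Every IRA of $L\Gamma$ is the law of $LH$ for an invariant random subgroup $H$. In particular, $\Gamma$ has the ISR property.*
2. *If $A$ is amenable, then every subalgebra $L\Gamma\subset N\subset A\rtimes\Gamma$ equals $(N\cap A)\rtimes\Gamma$.*
3. *Let $A$ be arbitrary, with center $L^\infty(X)$. The invariant subalgebras containing $A$ correspond bijectively to the equivariant measurable maps $x\mapsto H_x$ from $X$ to the space of subgroups of $\Gamma$, modulo null sets, by*
$$N=\overline{\operatorname{span}}^{\,w}\ \bigcup_{g\in\Gamma} A\,1_{\{x:\,g\in H_x\}}\,u_g .$$

*Conversely, if* (2) *holds for all trace-preserving actions of $\Gamma$ on amenable tracial algebras, then $R=\{e\}$.*

This answers the two questions mentioned above. The main ingredient is a theorem on positive definite functions, which are always normalized to equal $1$ at the identity. Such a function is *tempered* if it extends to a state on the reduced group $C^*$-algebra. Write
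$$\gamma\cdot(g,h)=(\gamma g\gamma^{-1},\gamma h\gamma^{-1}).$$

**Theorem C.** *Let $F$ be a positive definite function on $\Gamma\times\Gamma$ such that $F(\gamma\cdot\alpha)=F(\alpha)$ for all $\gamma$ and $\alpha$. Suppose that the marginals $F(\cdot,e)$ and $F(e,\cdot)$ are tempered. Then $F(g,h)=0$ unless $hg^{-1}\in R$.*

Theorem C also applies to unital completely positive (ucp) maps, and to invariance under a normal subgroup.

**Corollary D.** *Let $\Sigma\lhd\Gamma$ have trivial amenable radical and trivial centralizer in $\Gamma$. Every $\Sigma$-conjugation-invariant Borel probability measure on the trace-preserving ucp maps of $L\Gamma$, with the point-ultraweak topology, is concentrated on Fourier multipliers. In particular, every subalgebra of $L\Gamma$ normalized by $\Sigma$ is $LH$ for a subgroup $H$.*

Taking $\Sigma=\Gamma$, every group with trivial amenable radical is *IRM rigid* in the sense of [AGHJ]. Our results do not subsume the known rigidity results for particular groups with nontrivial radical, such as amenable mixed identity-free groups.

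### Tools

Restriction to a subgroup and extension by zero from a subgroup both preserve positive definiteness and temperedness. A positive definite function supported on an amenable subgroup is tempered. Besides textbook facts, we use the following results.

**(F)** [Fu, Proposition 7]. If $g\notin\operatorname{Rad}(\Gamma)$, then $g$ acts nontrivially on some compact $\Gamma$-space $X$ for which $\operatorname{Prob}(X)$ has no nonempty proper closed convex invariant subset.

**(H)** [H2, Theorem 4.3]. If $r\notin\operatorname{Rad}(\Gamma)$, then $0$ lies in the norm-closed convex hull of $\{\lambda(\gamma r\gamma^{-1}):\gamma\in\Gamma\}$ in $C_r^*(\Gamma)$. In particular, tempered conjugation-invariant positive definite functions vanish off the amenable radical, as first proved in [BKKO].

**(S)** The standard form [H1]. For a von Neumann algebra $\mathcal Q$, there are a unitary representation $\beta\mapsto U_\beta$ of $\operatorname{Aut}(\mathcal Q)$ on $L^2(\mathcal Q)$ and a map $\psi\mapsto\psi^{1/2}$ from normal states to unit vectors, with $U_\beta\psi^{1/2}=(\psi\circ\beta^{-1})^{1/2}$. The number $c=\langle\psi_1^{1/2},\psi_2^{1/2}\rangle$ is nonnegative and satisfies
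$$2-2c\le\|\psi_1-\psi_2\|\le2\sqrt{1-c^2}.$$
Thus $c=0$ exactly when $\psi_1$ and $\psi_2$ have orthogonal supports.

Positive definite functions on $\Gamma\times\Gamma$ are also used to study invariant random maps in [AGHJ]. The new method here is a zero–one law for decay modulo subgroups (Sections 3 and 4), combined with an amenability criterion (Section 2).

## 2. An amenability criterion

Call a subset of a group *normal* if it contains $e$ and is closed under inversion and conjugation. Write $G'$ for the commutator subgroup of $G$.

The first lemma is a variant of Trofimov's theorem on bounded automorphisms of graphs [T]. Its proof uses the rearrangement argument of Dicman's lemma.

**Lemma 2.1.** *Let $G$ be generated by a normal subset $T$ and act transitively on a set $X$. If $To$ is finite for some $o\in X$, then $G'o$ is finite.*

*Proof.* Let $C\subset G$ be a normal subset with $Co=\{c_1o,\dots,c_ko\}$, where $c_i\in C$. Then
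$$C^no=\bigcup_iC^{n-1}c_io=\bigcup_ic_iC^{n-1}o .$$
So every point of $C^no$ has the form $c_{i_1}\cdots c_{i_n}o$. In particular, the sets $T^mo$ are finite. They exhaust $X$.

For a given point of $C^no$, choose $(i_1,\dots,i_n)$ lexicographically least. Suppose that $i_j>i_{j+1}$. Write $c_{i_j}c_{i_{j+1}}=c_{i_{j+1}}c'$ with $c'\in C$, and express the point $c'c_{i_{j+2}}\cdots c_{i_n}o\in C^{n-j}o$ by a word of length $n-j$ in the $c_i$. This produces a smaller word, a contradiction. Hence the indices are nondecreasing, and
$$\langle C\rangle o\subset\langle c_1\rangle\cdots\langle c_k\rangle o. \tag{1}$$

Let $I$ be the set of elements of $G$ all of whose cycles on $X$ are finite. By (1) with $C=I\cap T^m$, the normal subgroup $\langle I\cap T^m\rangle$ has a finite orbit. By transitivity all its orbits are finite, so it is contained in $I$. Taking the union over $m$ shows that $I$ is a normal subgroup.

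The stabilizer of $o$ preserves each finite set $T^mo$, so it lies in $I$. Thus $T$ has finite image in $G/I$. A group generated by a finite normal subset has center of finite index, so $(G/I)'$ is finite by Schur's theorem. Every element of $G'$ therefore has a positive power in $I$, and so belongs to $I$ by the definition of $I$.

Finally, $G'$ is generated by the commutators of elements of $T$, which lie in $I\cap T^4$. We have seen that $\langle I\cap T^4\rangle o$ is finite. ∎

Let $T$ be a normal subset of a group $Q$. For an ultrafilter $\omega$ on $T$, define the subgroup
$$K_\omega=\{x\in Q:\ t\mapsto txt^{-1}\text{ is constant on some member of }\omega\}. \tag{2}$$

**Proposition 2.2.** *Suppose that, for every ultrafilter $\omega$ on $T$, the set $T$ meets only finitely many left cosets of $K_\omega$. Then $G=\langle T\rangle$ is amenable.*

*Proof.* The set
$$D=\{x\in G':\{txt^{-1}:t\in T\}\text{ is finite}\}$$
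is a normal subgroup of $G$. For $x\in D$, Lemma 2.1 applied to the $G$-conjugacy class of $x$ shows that $x$ has finitely many $G'$-conjugates. Hence every finitely generated subgroup of $D$ has center of finite index, and $D$ is amenable.

Let $L\le G'$ be finitely generated. Lemma 2.1 applied to $G/(G\cap K_\omega)$ shows that $L\cap K_\omega$ has finite index in $L$, so it is finitely generated. There is therefore a single set $T_\omega\in\omega$ on which $t\mapsto txt^{-1}$ is constant for every $x\in L\cap K_\omega$.

By compactness of the space of ultrafilters, finitely many sets $T_{\omega_1},\dots,T_{\omega_n}$ cover $T$. The finite-index subgroup $L\cap K_{\omega_1}\cap\dots\cap K_{\omega_n}$ of $L$ is then contained in $D$. Thus $G'/D$ is locally finite. Since $G/G'$ is abelian, $G$ is amenable. ∎

## 3. Decay modulo subgroups

Let $\pi$ be a unitary representation of a countable group $G$ on a separable Hilbert space $\mathcal H$. For $J\le G$, let $z_J$ be the projection onto the closed subspace
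$$\{\zeta:\ \pi(\alpha_n)\zeta\to0\text{ weakly whenever the cosets }\alpha_nJ\text{ are pairwise distinct}\}.$$
If $J$ has finite index, then $z_J=1$. Let $\mathcal Z$ be the von Neumann algebra generated by all the $z_J$.

**Lemma 3.1.**

1. *$z_J\in\pi(G)''$. If a unitary $U$ and an automorphism $\vartheta$ of $G$ satisfy $U\pi(\alpha)U^*=\pi(\vartheta(\alpha))$ for all $\alpha$, then $Uz_JU^*=z_{\vartheta(J)}$. In particular, $z_J$ commutes with $\pi(J)$.*
2. *If $[J:J\cap L]<\infty$, then $z_J\le z_L$.*
3. *$\mathcal Z$ is abelian, and $\mathcal Zz_J\subset\pi(J)''z_J$.*
4. *$z_Jz_L=z_{J\cap L}$.*

*Proof.* Let $\mathcal W_J$ be the set of weak operator limits of sequences $\pi(\alpha_n)$ with the cosets $\alpha_nJ$ pairwise distinct. The unit ball of $\mathbb B(\mathcal H)$ is sequentially compact in the weak operator topology, so
$$z_J\mathcal H=\bigcap_{x\in\mathcal W_J}\ker x,\qquad 1-z_J=\bigvee_{x\in\mathcal W_J}\operatorname{supp}(x^*x).$$
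Thus $z_J\in\pi(G)''$. The rest of item 1 follows from the definition.

In item 2, each coset of $J$ meets only finitely many cosets of $L$. A sequence in distinct cosets of $L$ therefore has a subsequence in distinct cosets of $J$. So $\mathcal W_L\subset\mathcal W_J$.

For item 3, let $x=\lim\pi(\alpha_n)\in\mathcal W_L$. After passing to a subsequence, the cosets $\alpha_nJ$ are either pairwise distinct or all equal. In the first case $xz_J=0$. In the second, $x\in\pi(\alpha_1)\pi(J)''$, so $x^*x\in\pi(J)''$. In both cases $x^*x$ belongs to the von Neumann algebra
$$\pi(J)''z_J\oplus\mathbb B((1-z_J)\mathcal H).$$
Hence so does $z_L$, for every $L$. This proves item 3.

Finally, $G/(J\cap L)$ embeds in $G/J\times G/L$, so passing to subsequences gives $\mathcal W_{J\cap L}=\mathcal W_J\cup\mathcal W_L$. Thus $z_{J\cap L}=z_J\wedge z_L$, which equals $z_Jz_L$ by item 3. ∎

## 4. Proof of Theorem C

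Let $\mathcal P$ be the set of positive definite functions $F$ on $\Gamma\times\Gamma$ that have tempered marginals and satisfy
$$F(g,h)\ne0\ \Longrightarrow\ F(g\cdot\beta)=F(h\cdot\beta)=F(\beta)\quad\text{for all }\beta\in\Gamma\times\Gamma. \tag{3}$$
These conditions are closed under pointwise limits, so $\mathcal P$ is compact. Let $\mathcal C$ be its closed convex hull, which is also compact. By Milman's theorem, the extreme points of $\mathcal C$ belong to $\mathcal P$.

**Proposition 4.1.** *For every extreme point $F$ of $\mathcal C$ there is an amenable subgroup $R_F\le\Gamma$ such that $F(g,h)=0$ unless $hg^{-1}\in R_F$.*

*Proof.* Let $\Lambda\le\Gamma$ be the stabilizer of $F$ under diagonal conjugation. By (3), $F$ is supported on $G=\Lambda\times\Lambda$. We show that $R_F=\operatorname{Rad}(\Lambda)$ works.

Let $(\pi,\mathcal H,\xi)$ be the GNS triple of $F|_G$, and put $\varphi(x)=\langle x\xi,\xi\rangle$. The formula $\sigma_\gamma\pi(\alpha)\xi=\pi(\gamma\cdot\alpha)\xi$ defines a unitary representation of $\Lambda$ with
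$$\sigma_\gamma\xi=\xi,\qquad\sigma_\gamma\pi(\alpha)\sigma_\gamma^*=\pi(\gamma\cdot\alpha).$$
We use the projections of Section 3 for this $\pi$. For $K\le\Lambda$, put $p_K=z_{K\times K}$. Then $\sigma_\gamma p_K\sigma_\gamma^*=p_{\gamma K\gamma^{-1}}$.

**Step 1.** *For $\alpha=(g,h)\in G$ and $K\le\Lambda$, at least one of the following holds:*

* **(I)** $\varphi(\pi(\alpha)zp_K)=0$ *for all* $z\in\mathcal Z$;
* **(II)** $p_{gKg^{-1}}\xi=p_{hKh^{-1}}\xi=\pi(\alpha)p_K\pi(\alpha)^*\xi=p_K\xi$.

Suppose that $KgK/K$ or $KhK/K$ is infinite. Choose $k_n\in K$ such that the elements $(k_ng,k_nh)$ lie in distinct left cosets of $K\times K$. For $\beta\in K\times K$, the elements $k_n\cdot(\alpha\beta)$ lie in these same cosets. Since $\sigma_{k_n}$ fixes both $\xi$ and $p_K\xi$,
$$\langle\pi(\alpha\beta)p_K\xi,\xi\rangle=\langle\pi(k_n\cdot(\alpha\beta))p_K\xi,\xi\rangle\longrightarrow0 .$$
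Thus $\varphi(\pi(\alpha)xp_K)=0$ for every $x\in\pi(K\times K)''$. Lemma 3.1(3) gives (I).

Otherwise, $[K:K\cap\gamma K\gamma^{-1}]<\infty$ for both $\gamma=g$ and $\gamma=h$. Let $J$ be any of $K\times K$, $K\times\Lambda$, $\Lambda\times K$. By Lemma 3.1(2),
$$z_J\le z_{\gamma\cdot J}=\sigma_\gamma z_J\sigma_\gamma^*.$$
These two projections have the same value under $\varphi$, so $z_{\gamma\cdot J}\xi=z_J\xi$. Taking $J=K\times K$ gives $p_{gKg^{-1}}\xi=p_{hKh^{-1}}\xi=p_K\xi$. The other two choices of $J$, with Lemma 3.1(3) and (4), give
$$\pi(\alpha)p_K\pi(\alpha)^*\xi=z_{gKg^{-1}\times\Lambda}\,z_{\Lambda\times hKh^{-1}}\,\xi=z_{K\times\Lambda}\,z_{\Lambda\times K}\,\xi=p_K\xi .$$
So (II) holds.

**Step 2.** *We have $\varphi(xp_K)=\varphi(p_Kx)$ for all $x\in\pi(G)''$ and $K\le\Lambda$.*

We claim that $\varphi((1-p_K)\pi(\alpha)p_K)=0$ for all $\alpha\in G$. In case (I), take $z=\pi(\alpha)^*(1-p_K)\pi(\alpha)$, which lies in $\mathcal Z$. In case (II), put $p'=\pi(\alpha)p_K\pi(\alpha)^*$. It commutes with $p_K$, so
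$$\varphi((1-p_K)\pi(\alpha)p_K)=\langle\pi(\alpha)\xi,(1-p_K)p'\xi\rangle=0 .$$
The claim gives $\varphi(xp_K)=\varphi(p_Kxp_K)$ for all $x\in\pi(G)''$. Taking adjoints completes the step.

**Step 3 (zero–one law).** *If $p_K\xi\neq0$, then for every $\varepsilon>0$ the set $\{\alpha:|F(\alpha)|\ge\varepsilon\}$ meets only finitely many left cosets of $K\times K$.*

Let $\mathcal L$ be the countable set of $\Lambda$-conjugates of $K$. Let $Y$ be the compact space of subsets of $\mathcal L$, with the conjugation action of $\Lambda$. Put $Y_L=\{y\in Y:L\in y\}$.

The commuting projections $p_L$, $L\in\mathcal L$, determine a projection-valued measure $P$ on $Y$ with $P(Y_L)=p_L$. It satisfies $\sigma_\gamma P(D)\sigma_\gamma^*=P(\gamma D)$. The centralizer of $\varphi$ in $\pi(G)''$ is a von Neumann algebra, so by Step 2 it contains every $P(D)$. Define measures on $Y$ by
$$m_\alpha(D)=\varphi(\pi(\alpha)P(D))=\langle\pi(\alpha)P(D)\xi,P(D)\xi\rangle,\qquad \nu=m_{(e,e)}. \tag{4}$$
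Then $\nu$ is an invariant probability measure and $|m_\alpha(D)|\le\nu(D)$. Put
$$F_y(\alpha)=\frac{dm_\alpha}{d\nu}(y)\qquad(\alpha\in G),$$
and extend $F_y$ by zero to $\Gamma\times\Gamma$. Thus $F=\int F_y\,d\nu(y)$.

We check that $F_y\in\mathcal P$ for almost every $y$. Each check involves only countably many conditions, since coefficients can be taken in $\mathbb Q(i)$.

*Positive definiteness.* By (4), each matrix $[m_{\alpha_i^{-1}\alpha_j}(D)]_{i,j}$ is positive semidefinite for every Borel set $D$. The same therefore holds almost everywhere for the densities.

*Temperedness.* The vectors $\pi(e,h)\xi$ generate $\mathcal H$ under $\Lambda\times\{e\}$, and each has the tempered coefficient $F(\cdot,e)$. So $\pi(\cdot,e)$ extends to $C_r^*(\Lambda)$. By (4), for finitely supported coefficients,
$$\Big|\sum_gc_g\,m_{(g,e)}(D)\Big|\le\Big\|\sum_gc_g\lambda(g)\Big\|\,\nu(D).$$
Hence $F_y(\cdot,e)$ is tempered almost everywhere. The other marginal is treated in the same way.

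*Condition* (3). From $m_{\gamma\cdot\alpha}(\gamma D)=m_\alpha(D)$ we get, almost everywhere,
$$F_{\gamma y}(\gamma\cdot\alpha)=F_y(\alpha)\qquad(\gamma\in\Lambda). \tag{5}$$
Apply Step 1 to $\alpha=(g,h)\in G$ and $L\in\mathcal L$. In case (I), $F_y(\alpha)=0$ for almost every $y\in Y_L$. In case (II), the sets $Y_L$, $Y_{gLg^{-1}}$ and $Y_{hLh^{-1}}$ agree up to null sets. Thus, for almost every $y$,
$$F_y(g,h)\neq0\ \Longrightarrow\ gy\subset y\ \text{ and }\ hy\subset y .$$
Since $F_y(\alpha^{-1})=\overline{F_y(\alpha)}$, the same inclusions hold for $g^{-1}$ and $h^{-1}$. So $gy=hy=y$, and (5) gives (3) for $F_y$.

It follows that the average of $F_y$ over any set of positive measure belongs to $\mathcal C$. Since $F$ is extreme, every such average equals $F$. The set $Y_K$ has measure $\|p_K\xi\|^2>0$, so
$$F(\alpha)=\|p_K\xi\|^{-2}\langle\pi(\alpha)p_K\xi,p_K\xi\rangle\qquad(\alpha\in G).$$
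The definition of $p_K$ now gives Step 3.

**Step 4.** *Construction of subgroups $K$ with $p_K\xi\ne0$.*

Let $q:\Lambda\to Q=\Lambda/\operatorname{Rad}(\Lambda)$ be the quotient map. By (H) applied to $\Lambda$, both marginals of $F$ vanish off $\operatorname{Rad}(\Lambda)$. For fixed $a$, vectors $\pi(a,b)\xi$ with distinct values of $q(b)$ are therefore orthonormal, and the same holds with the coordinates exchanged. By Bessel's inequality,
$$\{q(b):\ |F(a,b)|>\delta\ \text{ or }\ |F(b,a)|>\delta\}\ \text{ is finite}\qquad(a\in\Lambda,\ \delta>0). \tag{6}$$

Fix $0<\varepsilon\le1$ and put
$$\Omega=\{\alpha\in G:|F(\alpha)|\ge\varepsilon\},\qquad T=\{q(hg^{-1}):(g,h)\in\Omega\}.$$
The set $\Omega$ contains $(e,e)$ and is closed under inversion and diagonal conjugation by $\Lambda$. Since $h^{-1}g$ is conjugate to $(hg^{-1})^{-1}$, the set $T$ is a normal subset of $Q$.

Let $\omega$ be any ultrafilter on $T$. Define $K_\omega$ by (2), and put $K=q^{-1}(K_\omega)$. We show that $p_K\xi\ne0$.

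For each $t\in T$ choose $(g_t,h_t)\in\Omega$ such that $r_t=h_tg_t^{-1}$ satisfies $q(r_t)=t$. The unitaries $U_t=\pi(g_t,h_t)\sigma_{g_t}^*$ satisfy
$$U_t\pi(a,b)U_t^*=\pi(a,r_tbr_t^{-1}),\qquad|\langle U_t\xi,\xi\rangle|\ge\varepsilon .$$
Let $W$ be their weak operator limit along $\omega$, and let $v=W^*W\xi$. Then
$$\langle v,\xi\rangle=\|W\xi\|^2\ge\varepsilon^2. \tag{7}$$

Say that a statement holds for *most* $(t,s)$ if, for $\omega$-almost all $t$, it holds for $\omega$-almost all $s$. This defines an ultrafilter on $T\times T$, with limit $\operatorname{Lim}=\lim_{t\to\omega}\lim_{s\to\omega}$. The unit vectors $\zeta_{t,s}=U_t^*U_s\xi$ converge weakly to $v$ along it. With $d=r_s^{-1}r_t$, we have
$$\langle\pi(a,b)\zeta_{t,s},\zeta_{t,s}\rangle=F(a,dbd^{-1})=F(d^{-1}ad,b). \tag{8}$$

Fix $(a,b)\in G$ and suppose that the limit of (8) is nonzero. By (6), both $q(dbd^{-1})$ and $q(d^{-1}ad)$ lie in a fixed finite set for most $(t,s)$. They are therefore equal to constants $c,c'$ for most $(t,s)$. That is,
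$$t\,q(b)\,t^{-1}=s\,c\,s^{-1},\qquad s\,q(a)\,s^{-1}=t\,c'\,t^{-1}.$$
Let $T_0\in\omega$ be the set of $t$ for which these identities hold for $\omega$-almost all $s$. Fixing one $t\in T_0$ in the second identity gives $q(a)\in K_\omega$. Any two elements of $T_0$ admit a common $s$, so the first identity shows that $t\,q(b)\,t^{-1}$ is constant on $T_0$. Hence $q(b)\in K_\omega$.

The limit of (8) thus vanishes off $K\times K$. Let $\alpha_1,\alpha_2,\dots$ lie in distinct left cosets of $K\times K$. Weak lower semicontinuity of the norm gives, for finitely supported coefficients,
$$\Big\|\sum_nc_n\pi(\alpha_n)v\Big\|^2\le\operatorname{Lim}\Big\|\sum_nc_n\pi(\alpha_n)\zeta_{t,s}\Big\|^2=\sum_n|c_n|^2 .$$
So $(\pi(\alpha_n)v)_n$ is the image of an orthonormal sequence under a bounded operator, and tends weakly to $0$. Thus $p_Kv=v$, and (7) gives $p_K\xi\neq0$.

**Step 5.** *Conclusion.*

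Keep the notation of Step 4. Let $S\subset\Lambda$ be the set of all coordinates of elements of $\Omega$. It is a normal subset of $\Lambda$. By Step 3, $S\subset\bigcup_{i=1}^ns_iK$ for some $s_i\in\Lambda$. Hence
$$S^2\subset\bigcup_iSs_iK=\bigcup_is_iSK\subset\bigcup_{i,j}s_is_jK .$$
Since $T\subset q(S^2)$, the set $T$ meets only finitely many left cosets of $K_\omega$.

This holds for every $\omega$, so $\langle T\rangle$ is an amenable normal subgroup of $Q$ by Proposition 2.2. But $Q$ has trivial amenable radical, so $T=\{e\}$. As $\varepsilon$ was arbitrary, Proposition 4.1 follows. ∎

**Proof of Theorem C.** The given function $F$ belongs to $\mathcal P$. Suppose that $r=hg^{-1}\notin R$, and let $\delta>0$. By (H), there is a finite convex combination with
$$\Big\|\sum_ic_i\lambda(\gamma_ir\gamma_i^{-1})\Big\|\le\delta .$$
Let $F_0$ be an extreme point of $\mathcal C$. The indicator function of the amenable subgroup $R_{F_0}$ is tempered. By Proposition 4.1,
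$$\Big|\sum_ic_iF_0(\gamma_i\cdot(g,h))\Big|\le\sum_ic_i\,1_{R_{F_0}}(\gamma_ir\gamma_i^{-1})\le\delta .$$
By the Krein–Milman theorem, the left side is at most $\delta$ for every $F_0\in\mathcal C$. For $F_0=F$ it equals $|F(g,h)|$. Hence $F(g,h)=0$. ∎

## 5. Proof of Theorem A

To treat invariant and random subalgebras together, fix a trace-preserving action $\theta$ of $\Gamma$ on $M$ such that
$$\theta_\gamma(A)=A,\qquad\theta_\gamma(u_g)=u_{\gamma g\gamma^{-1}}. \tag{9}$$
One example is $\theta_\gamma=\operatorname{Ad}u_\gamma$. The next lemma adapts the boundary argument of [AHO], [Z] and its appendix.

**Lemma 5.1.** *Let $P\subset M$ be an amenable $\theta$-invariant subalgebra, and let $\Psi:M\to P$ be a $\theta$-equivariant ucp map. Then $\Psi(Au_g)=0$ for every $g\notin R$.*

*Proof.* Take $X$ as in (F), and $x\in X$ with $gx\ne x$. Represent $C(X)$ on $L^2(M)$ by letting $f$ act on $\overline{Au_h}$ as the scalar $f(hx)$. This representation commutes with $A$.

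The unitaries $V_\gamma:m\mapsto\theta_\gamma(m)u_\gamma$ of $L^2(M)$ implement $\theta_\gamma$ on $M$ and map $Au_h$ onto $Au_{\gamma h}$. Writing $(\gamma f)(y)=f(\gamma^{-1}y)$, we obtain
$$V_\gamma fV_\gamma^*=\gamma f=u_\gamma fu_\gamma^*.$$

Since $P$ is injective, the set of ucp extensions $\widetilde\Psi:\mathbb B(L^2(M))\to P$ of $\Psi$ is nonempty. It is convex, point-ultraweakly compact, and stable under $\widetilde\Psi\mapsto\theta_\gamma\circ\widetilde\Psi\circ\operatorname{Ad}V_\gamma^*$. The states $\tau\circ\widetilde\Psi|_{C(X)}$ therefore form a nonempty closed convex invariant subset of $\operatorname{Prob}(X)$. By (F), one of them is $\delta_x$. Fix a corresponding $\widetilde\Psi$.

Choose $0\le f\le1$ with $f(x)=1$ and $f(gx)=0$, and put $f'=g^{-1}f$. Faithfulness of $\tau$ gives $\widetilde\Psi(1-f)=\widetilde\Psi(f')=0$. By the Cauchy–Schwarz inequality, for every $a\in A$,
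$$\Psi(au_g)=\widetilde\Psi(fau_g)=\widetilde\Psi(au_gf')=0. \qquad ∎$$

**Proposition 5.2.** *Let $N\subset M$ be $\theta$-invariant. If $A$ is amenable or $A\subset N$, then $N$ is graded. If $N$ is amenable, then $N\subset B$, and in particular $N$ is graded.*

*Proof.* The last assertion is Lemma 5.1 with $P=N$ and $\Psi=E_N$.

In the other two cases,
$$E_AE_N(Au_g)=0\qquad(g\notin R). \tag{10}$$
For amenable $A$, this is Lemma 5.1 with $\Psi=E_AE_N$. For $A\subset N$, it follows from $E_AE_N=E_A$.

Consider the $M$-bimodule $\mathcal K=L^2(M)\otimes_NL^2(M)$. Its cyclic vector $\eta=1\otimes1$ satisfies
$$\langle x\eta y,\eta\rangle=\tau(E_N(x)y).$$
Define unitary representations of $\Gamma\times\Gamma$ and of $\Gamma$ on $\mathcal K$ by
$$\rho(g,h)\zeta=u_g\zeta u_h^*,\qquad S_\gamma(x\eta y)=\theta_\gamma(x)\,\eta\,\theta_\gamma(y).$$
The second is well defined because $\theta$ preserves $\tau$ and commutes with $E_N$. By (9), $S_\gamma\rho(\alpha)\eta=\rho(\gamma\cdot\alpha)\eta$.

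Let $\mathcal Q$ be the commutant of the left and right actions of $A$ on $\mathcal K$. Both representations normalize $\mathcal Q$. Let $\psi_\alpha$ be the vector state of $\rho(\alpha)\eta$ on $\mathcal Q$, and use (S) to define
$$F(\alpha)=\big\langle\psi_\alpha^{1/2},\psi_{(e,e)}^{1/2}\big\rangle .$$
We have
$$\psi_\alpha^{1/2}=U_{\operatorname{Ad}\rho(\alpha)}\,\psi_{(e,e)}^{1/2},\qquad U_{\operatorname{Ad}S_\gamma}\,\psi_\alpha^{1/2}=\psi_{\gamma\cdot\alpha}^{1/2}.$$
So $F$ is positive definite and invariant under diagonal conjugation.

The support of $\psi_{(g,h)}$ is the projection onto $\overline{\mathcal Q'\rho(g,h)\eta}$, which is the closed span of $Au_g\eta u_h^*A$. By (S), $F(g,h)=0$ exactly when this space is orthogonal to $A\eta A$. This means that $\tau(E_N(au_g)u_h^*b)=0$ for all $a,b\in A$. Thus
$$F(g,h)=0\iff E_N(Au_g)\perp Au_h. \tag{11}$$

By (10), (11) and the self-adjointness of $E_N$ on $L^2(M)$, both marginals of $F$ are supported on $R$. They are therefore tempered. Theorem C and (11) give $E_N(Au_g)\perp Au_h$ whenever $h\notin Rg$. Hence $E_N(Au_g)\subset Bu_g$ for every $g$. By linearity and normality, $E_N(Bu_g)\subset Bu_g$. ∎

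**Proof of Theorem A.** Let $\mu$ be the IRA. Put
$$\widetilde A=L^\infty(\mu)\mathbin{\bar\otimes}A,\qquad \widetilde M=L^\infty(\mu)\mathbin{\bar\otimes}M=\widetilde A\rtimes\Gamma,$$
where the crossed product is taken for the trivial action on $L^\infty(\mu)$. View elements of $\widetilde M$ as bounded measurable $M$-valued functions of $N$. Since $\mu$ is invariant,
$$(\theta_\gamma f)(N)=u_\gamma\, f(u_\gamma^*Nu_\gamma)\,u_\gamma^*$$
defines a trace-preserving action on $\widetilde M$ that satisfies (9).

Let $\widetilde N$ consist of the functions with $f(N)\in N$ almost everywhere. It is a $\theta$-invariant subalgebra. For each $x\in M$, the map $N\mapsto E_N(x)$ is $\|\cdot\|_2$-continuous [HW, Corollary 2.12]. So $N\mapsto E_N(f(N))$ is measurable for every $f\in\widetilde M$, and
$$(E_{\widetilde N}f)(N)=E_N(f(N)).$$

In case (a), $\widetilde A$ is amenable. In case (b), $\widetilde A\subset\widetilde N$. In case (c), $\widetilde N$ is a direct integral of amenable algebras, hence amenable [Co]. Proposition 5.2 applies in each case.

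Applying it to the constant function $au_g$ gives $E_N(au_g)\in Bu_g$ almost everywhere. In case (c), it also gives $E_N(au_g)=0$ almost everywhere when $g\notin R$. Letting $g$ range over $\Gamma$, and $a$ over a countable $\|\cdot\|_2$-dense subset of $A$, completes the proof. ∎

## 6. Sharpness and the corollaries

**Example 6.1.** Let $\Sigma\lhd\Gamma$, and let $\Gamma$ act on $A=L\Sigma$ by conjugation. Then $M$ is the von Neumann algebra of the group
$$\{(g,h)\in\Gamma\times\Gamma:gh^{-1}\in\Sigma\}.$$
Here $A$ is generated by the $\lambda(s,e)$ with $s\in\Sigma$, and $u_g=\lambda(g,g)$.

Let $N$ be the fixed-point algebra of the flip $(g,h)\mapsto(h,g)$. It contains $L\Gamma$, so it is invariant. For $s\in\Sigma$,
$$E_N(\lambda(s,e))=\tfrac12\big(\lambda(s,e)+\lambda(s^{-1},e)\,u_s\big).$$
Thus, for a subgroup $H\le\Gamma$, the inclusion $E_N(A)\subset A\rtimes H$ forces $\Sigma\subset H$.

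For $\Sigma=R$, the algebra $A$ is amenable. So $R$ cannot be replaced by a smaller subgroup in Theorem A. For $\Sigma=\Gamma$ nonamenable, $N$ is not graded. So the hypotheses of Theorem A cannot all be dropped.

**Proof of Corollary B.** When $R=\{e\}$ we have $B=A$, and a graded $N$ is the weakly closed span of the spaces $N\cap Au_g$.

(1) For $A=\mathbb C$, a graded $N$ equals $LH$, where $H=\{g:u_g\in N\}$. The map $N\mapsto H$ is Borel and equivariant.

(2) An algebra $N\supset L\Gamma$ is invariant, hence graded by Theorem A(a). Moreover, $N\cap Au_g=(N\cap A)u_g$.

(3) Let $N\supset A$ be invariant. It is graded by Theorem A(b). The set $\{a\in A:au_g\in N\}$ is a weakly closed two-sided ideal of $A$, so it equals $Az_g$ for a central projection $z_g$. Clearly $z_e=1$, and invariance gives $u_hz_gu_h^*=z_{hgh^{-1}}$. Consequently,
$$(z_gu_g)^*=z_gu_{g^{-1}},\qquad(z_gu_g)(z_{g^{-1}kg}u_{g^{-1}kg})=z_gz_ku_{kg}.$$
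Hence $z_{g^{-1}}=z_g$ and $z_gz_k\le z_{kg}$. These relations say exactly that $H_x=\{g:z_g(x)=1\}$ is almost everywhere a subgroup, with $H_{hx}=hH_xh^{-1}$.

In the other direction, given such a map $x\mapsto H_x$, the same identities show that the span of the spaces $Az_gu_g$ is an invariant $*$-algebra containing $A$. Its weak closure determines the projections $z_g$ through its Fourier coefficients.

Finally, suppose that $R\ne\{e\}$. Example 6.1 with $\Sigma=R$ gives an amenable $A$ and an algebra $N\supset L\Gamma$ with $E_N(A)\not\subset A$. Such an $N$ is not of the form $A_0\rtimes\Gamma$ with $A_0\subset A$. ∎

**Proof of Corollary D.** For a trace-preserving ucp map $\Phi$ on $L\Gamma$, the function $(g,h)\mapsto\tau(\Phi(u_g)u_h^*)$ is positive definite by complete positivity, and both its marginals are $\delta_e$. If $\mu$ is the given measure, the same is true of
$$F(g,h)=\int|\tau(\Phi(u_g)u_h^*)|^2\,d\mu(\Phi).$$
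This function is invariant under diagonal conjugation by $\Sigma$. Theorem C for $\Sigma$ gives $F(a,b)=0$ for distinct $a,b\in\Sigma$.

Suppose that $F(g,h)\ne0$, and put $r=hg^{-1}$. Take $\gamma_i\in\Sigma$ such that the conjugates $\gamma_ir\gamma_i^{-1}$ are distinct, and put $(g_i,h_i)=\gamma_i\cdot(g,h)$. For $i\neq j$, the elements $g_i^{-1}g_j$ and $h_i^{-1}h_j$ are distinct and lie in $\Sigma$. The GNS vectors of the $(g_i,h_i)$ are therefore orthonormal, and each has inner product $F(g,h)$ with the cyclic vector. By Bessel's inequality, $r$ has only finitely many $\Sigma$-conjugates.

The elements of $\Gamma$ with finitely many $\Sigma$-conjugates form a normal subgroup $V$. The group $V\cap\Sigma$ has finite conjugacy classes, so it is amenable. It is normal in $\Sigma$, hence trivial. Thus $V$ centralizes $\Sigma$, and $V=\{e\}$.

It follows that $F(g,h)=0$ whenever $g\ne h$. So almost every $\Phi$ satisfies $\Phi(u_g)\in\mathbb Cu_g$ for all $g$. The last assertion follows by taking $\Phi=E_N$. ∎
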